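\documentclass[reqno,11pt]{amsart}
\usepackage[left=1.3in,right=1.3in,bottom=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{TheoremX}{Theorem}
\renewcommand{\theTheoremX}{\Alph{TheoremX}}
\newtheorem{CorollaryX}[TheoremX]{Corollary}
\newtheorem*{Conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\CA}{\mathcal A}
\newcommand{\CS}{\mathcal S}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\hmu}{\hat\mu}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\eq}{\mathrm{eq}}

\begin{document}

\title[Three or infinitely many closed Reeb orbits]{Three or infinitely many closed orbits for non-degenerate Reeb flows on the five-sphere}
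\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-degenerate Reeb flow on the boundary of a star-shaped domain in $\R^6$ has either exactly three or infinitely many prime closed orbits. No convexity, symmetry or index condition is imposed. The main step is to show that such a flow is dynamically convex whenever it has finitely many prime closed orbits. In $\R^{2n}$, we reduce the latter statement to one inequality between the numbers of orbits of index $n-1$ and of index $n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
Let $W\subset\R^{2n}$ be a star-shaped domain with smooth boundary. The Reeb flows on such boundaries are exactly the Reeb flows on the standard contact sphere $S^{2n-1}$. A flow is \emph{non-degenerate} if all of its closed orbits, including the iterated ones, are non-degenerate. It is a \emph{pseudo-rotation} if it has finitely many prime closed orbits, and \emph{dynamically convex} if all closed orbits have Conley--Zehnder index at least $n+1$. This paper is about the following two statements; see \cite{CGG1,CGG2}.

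\begin{Conjecture}
Assume that the Reeb flow on $\p W$ is non-degenerate.
\begin{itemize}
\item {\rm The $n$-or-$\infty$ conjecture:} the number of prime closed orbits is either $n$ or infinite.
\item {\rm The dynamical convexity conjecture:} if this number is finite, then the flow is dynamically convex.
\end{itemize}
\end{Conjecture}

We prove both for $n=3$. To our knowledge, this is the first sphere of dimension greater than three on which either statement is known for all non-degenerate flows.

For $n=2$, the dichotomy goes back to Hofer, Wysocki and Zehnder \cite{HWZ} in the dynamically convex case, and it now holds for all Reeb flows on $S^3$; see \cite{CGHP,CGHHL}. These proofs use tools specific to dimension three.

For $n\geq3$, the conjecture has two halves. The lower bound is the multiplicity problem of \cite{Ek}. A non-degenerate flow always has two prime closed orbits \cite{HL}. The bound $n$ is known for convex hypersurfaces \cite{LZ}, for dynamically convex flows, even degenerate ones \cite{CGG1}, and for non-degenerate flows under weaker restrictions on the indices \cite{DLLW,GGM} or the mean indices \cite{FZ}.

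The upper bound is the contact Hofer--Zehnder conjecture. It is known for lacunary flows \cite{Gu}, for non-degenerate flows all of whose orbits are elliptic \cite{DLR}, and for non-degenerate dynamically convex flows on centrally symmetric hypersurfaces \cite{CGG1}. The closest predecessor of this paper is \cite{CGG3}. There \c Cineli, Ginzburg and G\"urel show that a non-degenerate dynamically convex pseudo-rotation has at most $2n-3$ prime closed orbits, and hence exactly three when $n=3$.

Less is known about the dynamical convexity conjecture. A non-degenerate pseudo-rotation has no orbits of negative mean index \cite{CGG2} and, in $\R^6$, none of zero mean index \cite{DLLW}.

\subsection{Main results and a discussion}

\begin{TheoremX}\label{thm:main}
Assume that the Reeb flow on the boundary of a star-shaped domain in $\R^6$ is non-degenerate and has finitely many prime closed orbits. Then the flow is dynamically convex. It has exactly three prime closed orbits, and all three are elliptic.
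\end{TheoremX}

\begin{CorollaryX}\label{cor:main}
Every non-degenerate Reeb flow on the standard contact $S^5$ has either three or infinitely many prime closed orbits. It has infinitely many as soon as one closed orbit is not elliptic or has index at most three.
\end{CorollaryX}

Theorem \ref{thm:main} is deduced from two results, the first of which holds in all dimensions. Let $M_d$ be the number of good closed orbits of index $d$. We call a prime orbit \emph{definite} if it is elliptic and its rotation numbers $\theta_1,\dots,\theta_{n-1}$ have the following property: for every $\eps>0$ there is $k\in\N$ such that all fractional parts $\{k\theta_l\}$ lie in $(0,\eps)$. (See Section \ref{sec:index} for the terminology.)

\begin{TheoremX}\label{thm:criterion}
Consider a non-degenerate pseudo-rotation on the boundary of a star-shaped domain in $\R^{2n}$, $n\geq2$. Then all closed orbits have positive mean index, so that the numbers $M_d$ are finite, and the following conditions are equivalent:
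\begin{itemize}
\item[(a)] the flow is dynamically convex;
\item[(b)] $M_{n-1}\leq M_n$;
\item[(c)] the flow has a definite orbit.
\end{itemize}
\end{TheoremX}

\begin{TheoremX}\label{thm:ineq}
Every non-degenerate pseudo-rotation on the boundary of a star-shaped domain in $\R^6$ satisfies $M_2\leq M_3$.
\end{TheoremX}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
The flow is dynamically convex by Theorems \ref{thm:criterion} and \ref{thm:ineq}. By \cite[Cor.\ B]{CGG3}, a non-degenerate dynamically convex pseudo-rotation on a star-shaped hypersurface in $\R^6$ has exactly three prime closed orbits, all of them elliptic. The corollary restates the theorem.
\end{proof}

The proofs start as in \cite{CGG1,CGG2}, following the strategy of \cite{Sh}. The dimension of the filtered symplectic homology of a pseudo-rotation is bounded. By the Smith inequality, it equals its maximum on arbitrarily long action intervals. In \cite{CGG1}, dynamical convexity is then used to show that the maximum is one.

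Without dynamical convexity, the difficulty lies with the orbits of low index. They have small action, far from the long intervals, and their contributions can cancel each other. We reach them by working with both positive and negative actions. On the long intervals, positive or negative, we determine which Floer generators extend to cycles (Proposition \ref{prop:stable}). The product of two such cycles, with large and nearly opposite actions, is a cycle of small action whose leading term can be computed locally (Lemma \ref{lem:local}).

This observation is used twice. For a definite orbit, it gives a class which is invertible up to a small action shift and thereby identifies a long interval with the initial one. In $\R^6$, it gives exactly the cycles missing from a Smith-type rank count in degrees one and three, which then proves Theorem \ref{thm:ineq}.

Several tools are borrowed. Computing products by zero-energy curves goes back to \cite{Se,CGG0} and parallels the level products of \cite{GH}. The identity behind Lemma \ref{lem:double} is a Floer-theoretic Cartan relation; cf.\ \cite{Wi,SW}. The recurrence in Section \ref{sec:count} is a simple case of the theorems from \cite{LZ,GG}.

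\begin{Remark}
We do not prove the conjectures for $n\geq4$, and we prove nothing about degenerate flows. For $n\geq4$, Theorem \ref{thm:criterion} reduces the dynamical convexity conjecture to inequality (b). Remark \ref{rmk:dim} shows where our proof of this inequality needs $n=3$.
\end{Remark}

\section{Preliminaries}

From now on the flow on $\p W\subset\R^{2n}$ is a non-degenerate pseudo-rotation, $m=n-1$, and all homology is taken over $\F=\F_2$.

\subsection{Iterates and indices}\label{sec:index}
For a prime orbit $x$ of period $\CA(x)$ we consider the iterates $x^k$ for all integers $k\neq0$. The orbit $x^k$ has \emph{multiplicity} $k$ and action $k\CA(x)$. Negative iterates are auxiliary and are never included when we count orbits. Let $\CS\subset\R$ consist of zero and the actions of all iterates, and let $c>0$ be the smallest period.

Denote the Conley--Zehnder index by $\mu$ and the mean index by $\hmu$. Every prime orbit $x$ has $e\leq m$ irrational \emph{rotation numbers} $\theta_1,\dots,\theta_e\in(0,1)$, one for each conjugate pair of unit Floquet multipliers, such that
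\begin{equation}\label{eq:index}
\mu(x^k)=k\hmu(x)+\sum_{l=1}^e\big(1-2\{k\theta_l\}\big),\qquad k\neq0;
\end{equation}
see, e.g., \cite[Sec.\ 2.1]{CGG3}. The orbit is elliptic when $e=m$, and then $\mu(x^k)\equiv m \pmod 2$ for all $k$. The iterate $x^k$ is \emph{good} if $\mu(x^k)\equiv\mu(x)\pmod 2$ and \emph{bad} otherwise. Odd iterates are good, and the even iterates of $x$ are either all good or all bad. When $a$, $b$ and $a+b$ are non-zero, \eqref{eq:index} gives
\begin{equation}\label{eq:defect}
\delta(a,b):=\mu(x^a)+\mu(x^b)-\mu(x^{a+b})=\sum_{l=1}^e\pm1,
\end{equation}
where the $l$th sign is positive if and only if $\{a\theta_l\}+\{b\theta_l\}<1$.

We will use the following standard fact. Given an element $\alpha$ of a torus and an open set $U$, the set of integers $k$ with $k\alpha\in U$ is either empty or has bounded gaps.

\subsection{Floer homology for all slopes}\label{sec:floer}
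Let $r$ be the function, homogeneous of degree two, which equals one on $\p W$. We smooth it near the origin so that its only critical point is a non-degenerate minimum there. A Hamiltonian $H=h(r)$ is \emph{radial} if
\begin{itemize}
\item $h'$ vanishes nowhere, and it is so small on $W$ that the origin is the only 1-periodic orbit in $W$ and is non-degenerate;
\item $h''\neq0$ wherever $h'\in\CS$;
\item at infinity $h'$ is a constant outside $\CS$, called the \emph{slope}.
\end{itemize}
The non-constant 1-periodic orbits of $H$ form Morse--Bott circles of action $rh'-h$. Each circle contributes two generators to the Floer complex \cite{BO}. If $H$ is radial, then so is $H/2$.

For $t\in\R$, let $V^t$ be the Floer homology for the slope $t+\eps$, and let $V^{t-}$ be that for the slope $t-\eps$, where $\eps>0$ is small. The following facts are standard; see \cite{CO,Ri,DUZ}.

\begin{itemize}
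\item[(F1)] There are continuation maps $V^s\to V^t$ for $s\leq t$, which are isomorphisms when $(s,t]\cap\CS=\emptyset$. For $t\geq0$, the space $V^t$ is the filtered symplectic homology of $W$. It equals $\F$ in degree $n$ when $0\leq t<c$, and $\varinjlim V^t=0$.
\item[(F2)] Poincar\'e duality gives $\dim V^{-t}=\dim V^t$ for $t\notin\CS$.
\item[(F3)] There are commutative and associative pair-of-pants products
\[
V^s\otimes V^t\to V^{s+t},\qquad s,t\in\R,
\]
of degree $-n$. For $s\geq0$, let $e_s\in V^s$ be the image of the generator of $V^0$. Multiplication by $e_s$ is the continuation map.
\end{itemize}
The signs of the slopes play no role in (F3). At infinity the Hamiltonian term of the Floer equation is $r\beta$, for a closed one-form $\beta$ on the surface whose residues are the slopes, and the maximum principle needs only $d\beta=0$.

Next we describe how $V^t$ changes at $t=\tau\neq0$. A \emph{$\tau$-Hamiltonian} is a radial Hamiltonian with $h'=\tau-\eps$ on $[2,R]$, $h''>0$ on $(R,R+1)$, and $h'=\tau+\eps$ on $[R+1,\infty)$. Its circles in $\{r>R\}$, which we call \emph{outer}, correspond to the iterates $y$ with $\CA(y)=\tau$. They all have the same Hamiltonian action. We take $R$ so large that this action exceeds the actions of all other orbits. The action filtration then gives an exact triangle
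\begin{equation}\label{eq:triangle}
V^{\tau-}\longrightarrow V^\tau\xrightarrow{\ \rho\ }L^\tau\longrightarrow V^{\tau-}[-1],\qquad L^\tau=\bigoplus_{\CA(y)=\tau}L(y).
\end{equation}
Whether $y$ is good or bad, the local homology $L(y)$ has a basis $\check y,\hat y$ of degrees $\mu(y)$ and $\mu(y)+1$. These are the point class and the fundamental class of the circle. The triangle and the splitting of $L^\tau$ do not depend on the choices. For $\tau>0$ they can also be read off any convex radial Hamiltonian of slope greater than $\tau$. In particular,
\begin{equation}\label{eq:euler}
\chi(V^t)=(-1)^n\quad\text{for }t\geq0.
\end{equation}

We say that a generator of $L(y)$ \emph{lifts} if it lies in the image of $\rho$. To detect this on the chain level, add to $H$ a small autonomous function which is constant near each circle. This creates no new orbits. It can be arranged to make the actions of different circles distinct, with ties broken in any prescribed order. We call the resulting Hamiltonian \emph{separated}. The \emph{leading term} of a chain is its term of highest action. A generator which lifts is the leading term of a cycle, whatever the order. The converse holds when $y$ comes first among the outer circles.

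Finally, let $\Lambda$ be the finite set of the ratios $\hmu(x)/\CA(x)$.

\begin{Lemma}[cf.\ \cite{CGG1,CGG2}]\label{lem:bounded}
The number $D:=\sup_{t\in\R}\dim V^t$ is finite. There is a constant $C_1$ such that, for large $t$, the space $V^t$ is supported in the degrees lying within $C_1$ of the set $t\Lambda$.
\end{Lemma}

\begin{proof}
By (F1), $e_{C_0}=0$ for some $C_0$. By (F3), the map $V^{t-C_0}\to V^t$ vanishes. Hence, for $t>C_0$, the space $V^t$ injects into the homology of the action window $(t-C_0,t]$. The number of orbits in this window is bounded, and $|\mu-\hmu|\leq m$ for each of them. Negative $t$ are covered by (F2).
\end{proof}

\section{The circle action and doubling}

\subsection{An equivariant model}
We need a form of Smith theory which keeps track of the parity of degrees. It is obtained from a finite-dimensional reduction.

Let $H$ be a separated Hamiltonian. Let $C$ be the graded vector space spanned by the origin and by the two generators of each circle, filtered by the action. Define $C'$ in the same way for $H/2$. The double covers of the circles of $H/2$ are the circles of $H$ of even multiplicity.

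\begin{Proposition}\label{prop:model}
There are filtration-preserving operators $\p,\Delta_1,\Delta_2,\dots$ on $C$, with $\deg\p=-1$ and $\deg\Delta_j=2j-1$, and a differential $\p'$ on $C'$ with the following properties.
\begin{itemize}
\item[(i)] $(C,\p)$ and $(C',\p')$ are filtered complexes with the same graded barcodes as the Floer complexes of $H$ and $H/2$.
\item[(ii)] The operator $\p_T:=\p+\Delta_1+\Delta_2+\cdots$ satisfies $\p_T^2=0$.
\item[(iii)] There is a parity-preserving chain map $\iota\colon(C',\p')\to(C,\p_T)$ which sends action $\leq a$ to action $\leq2a$. It induces an isomorphism from the homology of every action window $(a,b]$ to that of the window $(2a,2b]$.
\end{itemize}
\end{Proposition}

A generator is the leading term of a cycle exactly when it starts a bar. By (i), this can be tested either in $(C,\p)$ or in the Floer complex.

\begin{proof}
\emph{Step 1: reduction.} We use the following results of Abbondandolo and Kang \cite{AK}. Let $G$ be a smooth 1-periodic Hamiltonian on $\R^{2n}$ whose Hessian is bounded above and below by positive constants. Assume that $G$ is non-resonant at infinity, i.e., that the loops $z$ with $\|\dot z-X_G(z)\|_{L^2}$ sufficiently small form a bounded set in $L^2$. Consider Clarke's dual functional on loops with zero mean,
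\[
\Psi_G(z)=\int_0^1\Big(G_t^*(J_0\dot z)-\tfrac12J_0\dot z\cdot z\Big)\,dt .
\]
For large $N$, fix the Fourier modes $1,\dots,N$ of $z$. Then $\Psi_G$ has a unique minimum over the remaining modes. The minimal value is a smooth function $\psi_G$ of the first $N$ modes, and it satisfies the Palais--Smale condition. Its critical points correspond to the 1-periodic orbits of $G$, with the same action and nullity and with Morse index $\mu-n$. The main theorem of \cite{AK} states that for non-degenerate $G$ the Morse complex of $\psi_G$ over $\F_2$ is isomorphic to the Floer complex of $G$, compatibly with the action filtrations.

Let $K$ be a large even integer and let $U_t$ be the flow of $\pi K|z|^2$. As in \cite{Vi}, we make the problem convex by a rotation, setting
\[
G_t(z)=\pi K|z|^2+H(U_{-t}z).
\]
The Hessian of $H$ is bounded, so $G$ meets the convexity requirement. It is non-resonant at infinity: otherwise rescaling would produce a closed Reeb orbit whose action is the slope of $H$. The loop $U_t$ identifies the Floer complexes of $H$ and $G$, preserving actions and shifting degrees by $2nK$. A small non-degenerate perturbation of $H$ near its circles changes $\psi_G$ by a uniformly small amount. Hence the sublevel sets of $\psi:=\psi_G$ compute the filtered Floer homology of $H$, up to a shift of degree by $2nK-n$.

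\smallskip
\emph{Step 2: symmetry.} The circle acts on loops by $(s\cdot z)(t)=U_{-s}z(t+s)$. This action preserves $\Psi_G$ and each Fourier mode. Thus $\psi$ is an invariant function whose critical set consists of the origin and finitely many non-degenerate circles.

As $K$ is even, the fixed points of $\Z/2\subset S^1$ are the loops $z(t)=w(2t)$. For these loops $\Psi_G(z)=2\Psi_{G'}(w)$, where $G'_t=\frac12G_{t/2}$ is the Hamiltonian built from $H/2$ and $K/2$. Take $N$ even. By uniqueness of the minimizer, the restriction of $\psi$ to the fixed subspace is $2\psi_{G'}$, reduced to $N/2$ modes. It computes the filtered Floer homology of $H/2$ with the degree shift $nK-n$. The two shifts differ by an even number.

\smallskip
\emph{Step 3: cells.} Choose $a<b$ so that $(a,b)$ contains all critical values. By equivariant Morse theory \cite{Wa}, the quotient $\{\psi\leq b\}/\{\psi\leq a\}$ is equivariantly homotopy equivalent to a finite based $S^1$-CW complex $X$, with the sublevel sets corresponding to subcomplexes. Each equivariant cell $S^1/\Z_k\times B^i$ splits into two ordinary cells $\sigma$ and $\hat\sigma$, of dimensions $i$ and $i+1$. By cellular approximation of the attaching maps, we can assume that the action map $S^1\times X\to X$ is cellular.

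The fundamental class of $S^1$ then acts on the reduced cellular chains of $X$ by an operator $\Delta$ of degree one. It commutes with the boundary operator $\p$ and is given by $\Delta\sigma=k\hat\sigma$ and $\Delta\hat\sigma=0$. It vanishes on cells fixed by $S^1$. Therefore $\Delta=0$ modulo two on the chains of $X^{\Z/2}$. The quotient by these chains is spanned by the pairs $\sigma,\hat\sigma$ with $k$ odd. It is acyclic for $\p+\Delta$, as one sees by filtering by $i$, and the same holds in every action window. So the inclusion of the chains of $X^{\Z/2}$ has the properties listed in (iii).

Finally, choose filtered deformation retractions of the cellular complexes of $X$ and $X^{\Z/2}$ onto the homologies of their associated graded complexes, which are $C$ and $C'$. The homological perturbation lemma transfers $\p+\Delta$ to an operator $\p_T$ of the required form, and the inclusion to the map $\iota$. The series involved are finite for degree reasons.
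\end{proof}

Applying (iii) to a window containing a single circle, we get two ways of producing $\p_T$-cycles of pure parity. They apply to the circles with $h''>0$.
\begin{itemize}
\item[(T1)] If $y$ has odd multiplicity, then $\p_T\check y$ is a $\p_T$-cycle with leading term $\hat y$. Indeed, the window is $\p_T$-acyclic.
\item[(T2)] If a generator of $L(z)$ is the leading term of a $\p'$-cycle, then the generator of $L(z^2)$ of the same parity is the leading term of a $\p_T$-cycle. Indeed, $\iota$ is an isomorphism on the window.
\end{itemize}

We also need a fact from linear algebra. Let $E\subset C$ be an action sublevel, and take the homogeneous components of lowest degree of the elements of $\p_T(E)$. Their span has dimension $\dim\p_T(E)$ and contains $\p(E)$. Therefore,
\begin{equation}\label{eq:rank}
\dim H(E,\p_T)\leq\dim H(E,\p).
\end{equation}
In the case of equality, \emph{the component of lowest degree of every element of $\p_T(E)$ lies in $\p(E)$.} For $E=C$, \eqref{eq:rank} is the Smith inequality
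\begin{equation}\label{eq:smith}
\dim V^t\leq\dim V^{2t}.
\end{equation}

\subsection{Intervals of maximal dimension}
Fix an open interval $I\subset(0,\infty)\setminus\CS$ on which $\dim V^t=D$, and set $I_N=2^NI$. By (F2) and \eqref{eq:smith},
\begin{equation}\label{eq:max}
\dim V^t=D\quad\text{for all }t\in\pm I_N,\ N\geq0.
\end{equation}
The \emph{principal generator} of an iterate $y=x^k$ is the generator of $L(y)$ whose degree has the parity of $\mu(x)+1$. It is $\hat y$ when $y$ is good and $\check y$ when $y$ is bad.

\begin{Proposition}\label{prop:stable}
For every $\tau\in\pm I_N$, the image of $\rho\colon V^\tau\to L^\tau$ is the span of the principal generators.
\end{Proposition}

\begin{proof}
Since $\dim V^{\tau-}=\dim V^\tau$, the rank of $\rho$ is $\frac12\dim L^\tau$. So it suffices to show that every principal generator lifts. We use induction on $N$. For $N=0$ there are no orbits to consider.

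Let $N\geq1$, let $\CA(y)=\tau$, and let $g$ be the principal generator of $y$. Take a separated $\tau$-Hamiltonian for which $y$ is the first outer circle, and let $E\subset C$ be the sublevel below $y$. Then $H(E,\p)=V^{\tau-}$ and $H(E,\p_T)\cong V^{(\tau/2)-}$. Both spaces have dimension $D$, so equality holds in \eqref{eq:rank}.

There is a $\p_T$-cycle of the form $g+v$ with $v\in E$. If $y$ has odd multiplicity, this is (T1). Otherwise $y=z^2$. The principal generator of $z$ lifts by induction and has the same parity as $g$, so (T2) applies.

Now $\p_Tg=\p_Tv\in\p_T(E)$. Either $\p g=0$, or $\p g$ is the component of $\p_Tg$ of lowest degree. In both cases $\p g\in\p(E)$. Thus $g$ is the leading term of a $\p$-cycle, and it lifts.
\end{proof}

\section{Products}

\subsection{Leading terms of products}
The actions in the next lemma may have either sign.

\begin{Lemma}\label{lem:local}
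Let $x$ be a prime orbit, and let $a$, $b$, $a+b$ be non-zero. Assume that $\xi\in V^{a\CA(x)}$ and $\eta\in V^{b\CA(x)}$ satisfy $\rho(\xi)=\hat x^a$ and $\rho(\eta)=\hat x^b$.
\begin{itemize}
\item[(i)] If $\delta(a,b)=m$, then $\rho(\xi\eta)=\hat x^{a+b}$.
\item[(ii)] If $\delta(a,b)=m-1$, the orbits $x^a$ and $x^b$ are good, and $x^{a+b}$ is bad, then $\rho(\xi\eta)=\check x^{a+b}$.
\end{itemize}
\end{Lemma}

\begin{proof}
\emph{Step 1: zero curvature.} Set $(\tau_1,\tau_2,\tau_3)=\CA(x)\cdot(a,b,a+b)$ and $(\eps_1,\eps_2,\eps_3)=(\eps,\eps,2\eps)$. Choose an increasing function $f(r)$ which has small derivative on $W$ and equals $r$ for $r\geq2$. Choose $g(r)$ with $g=-f$ for $r\leq R$, $g''>0$ on $(R,R+1)$, and $g'=1$ for $r\geq R+1$. Then $H_i=\tau_if+\eps_ig$ is a $\tau_i$-Hamiltonian. Its outer circles lie at the level $r_0$ where $g'(r_0)=0$, and they have action $-\eps_ig(r_0)\approx\eps_iR$. The other actions are bounded independently of $R$.

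On the pair of pants take closed one-forms $\beta$ and $\beta'$ equal to $\tau_i\,dt$ and $\eps_i\,dt$ on the $i$th end. Define the product using the Hamiltonian one-form $f\beta+g\beta'$, in the Morse--Bott setting; cf.\ \cite{BO,Ue}. This form has zero curvature. Hence the energy of a solution is the sum of the input actions minus the output action.

It follows that an outer output requires two outer inputs, and that the energy is then zero. A solution of zero energy lies at the level $r_0$ and satisfies $du=\mathcal R\otimes\beta$, where $\mathcal R$ is the Reeb field. So the solutions with inputs on the circles of $x^a$ and $x^b$ are
\[
u_s(z)=x\Big(s+\int^z\beta\Big),\qquad s\in\Theta:=\R/\CA(x)\Z .
\]
Their output lies on the circle of $x^{a+b}$, and each of the three evaluation maps sends $\Theta$ diffeomorphically onto the corresponding circle.

\smallskip
\emph{Step 2: linearization.} At $u_s$ the linearized equation reads $(\nabla\zeta)^{0,1}=0$, where $\nabla$ is the flat symplectic connection given by the linearized Hamiltonian flows. At each end, $\zeta$ converges exponentially to a multiple of $\mathcal R$. For a solution $\zeta$, the norm $\|\nabla\zeta\|^2_{L^2}$ is a constant multiple of $\int\omega(\nabla\zeta\wedge\nabla\zeta)$, which vanishes by flatness and Stokes' theorem. Hence $\zeta$ is parallel, and so it is a constant multiple of $\mathcal R$. Thus the kernel is $T_s\Theta$.

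The index of the operator is the virtual dimension of the moduli space:
\[
\deg\hat x^a+\deg\hat x^b-n-\deg\check x^{a+b}=1+\delta(a,b)-m .
\]
In case (i) the moduli space $\Theta$ is therefore regular. It evaluates to the fundamental class of the output circle, which proves (i).

\smallskip
\emph{Step 3: the obstruction bundle.} In case (ii) the cokernels form a real line bundle $\mathcal O$ over $\Theta$. Perturb the equation slightly on a compact part of the surface. The solutions with the same asymptotic circles have small energy, so they cannot break and they stay close to $\Theta$. By the Lyapunov--Schmidt reduction they are the zeros of a section of $\mathcal O$. Hence the coefficient of $\check x^{a+b}$ is $w_1(\mathcal O)[\Theta]$.

Glue capping operators to the three ends. The result is a family of Cauchy--Riemann operators on a closed surface, and its determinant line is orientable. So $w_1(\mathcal O)$ is the sum of the classes $w_1$ of the determinant lines of the capping operators over the three circles. Such a line is non-orientable precisely when the orbit is bad \cite{BO}. Exactly one of our three orbits is bad, and hence $w_1(\mathcal O)\neq0$.
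\end{proof}

\subsection{Doubling a multiplication operator}
We use Seidel's equivariant pair-of-pants product \cite{Se}. The Floer complex of the second iterate of a Hamiltonian has a $\Z/2$-equivariant deformation over $\F[[\hbar]]$, whose homology we denote by $V^{2t}_\eq$. Applying the equivariant product to $v\otimes v$ defines a map
\[
P\colon V^t\to V^{2t}_\eq,\qquad P(0)=0 .
\]
By \cite[Thm.\ 1.3]{Se}, the module $V^{2t}_\eq$ has rank $\dim V^t$, and $P(V^t)$ spans it once $\hbar$ is inverted. When $\dim V^{2t}=\dim V^t$, the universal coefficient theorem shows that $V_\eq^{2t}$ is free and $V^{2t}_\eq/\hbar V^{2t}_\eq=V^{2t}$.

\begin{Lemma}\label{lem:double}
Let $\gamma\in V^a$, and assume that $\dim V^t=\dim V^{t+a}=D$. If multiplication by $\gamma$ vanishes on $V^t$, then multiplication by $\gamma^2$ vanishes on $V^{2t}$.
\end{Lemma}

\begin{proof}
The construction of the equivariant product applies to any punctured surface with a holomorphic involution fixing the output and with an invariant closed one-form. The auxiliary data are parametrized equivariantly by $S^\infty$, where the action is free, so transversality is generic. The resulting operations are invariant under deformations and compose under gluing; cf.\ \cite{Se,Wi}.

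Let $S$ be the pair of pants defining the product $V^a\otimes V^t\to V^{t+a}$. Its double cover branched at the second input and at the output has two inputs exchanged by the involution and one fixed input. Inserting $\gamma\otimes\gamma$ at the exchanged inputs, we obtain an $\F[[\hbar]]$-linear map
\[
\Sigma_\gamma\colon V^{2t}_\eq\to V^{2t+2a}_\eq .
\]
Modulo $\hbar$, this map is multiplication by $\gamma^2$.

For a point $q\in S$, let $S_q$ be the double cover of $S$ branched at $q$ and at the output, equipped with the pulled-back one-form. Insert $\gamma\otimes\gamma$ and $v\otimes v$ at its two pairs of inputs, where $v\in V^t$. The resulting class does not depend on $q$. As $q$ tends to the output, $S_q$ breaks into two copies of $S$ followed by Seidel's pair of pants. As $q$ tends to the second input, it breaks into Seidel's pair of pants followed by the surface defining $\Sigma_\gamma$. Hence
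\[
\Sigma_\gamma\big(P(v)\big)=P(\gamma v).
\]

By assumption the right-hand side is zero, so $\Sigma_\gamma$ vanishes once $\hbar$ is inverted. By \eqref{eq:smith} and the maximality of $D$, both its source and its target are free. Thus $\Sigma_\gamma=0$, and the lemma follows by reducing modulo $\hbar$.
\end{proof}

\section{Proof of Theorem \ref{thm:criterion}}

A dynamically convex flow has $M_{n-1}=M_n=0$, so (a) implies (b). In Section \ref{sec:count} we prove that the mean indices are positive and that (b) implies (c). In Section \ref{sec:definite} we prove that (c) implies (a).

\subsection{Counting orbits}\label{sec:count}
\emph{Step 1: the change of the Betti numbers.} Choose $s_1<s_2$ in $I$ so close that the segments $\lambda\cdot[s_1,s_2]$, $\lambda\in\Lambda$, are pairwise disjoint. Set $t_i=2^Ns_i$ with $N$ large. For $\lambda\in\Lambda$, let $m_d^\lambda$ be the number of good orbits with ratio $\lambda$, index $d$ and action in $(t_1,t_2]$. Let $b_d^\lambda(t_i)$ be $\dim V_d^{t_i}$ if $|d-\lambda t_i|\leq C_1$, and zero otherwise.

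By Proposition \ref{prop:stable} and \eqref{eq:triangle}, a good orbit of index $\mu$ and action in $I_N$ removes one dimension in degree $\mu-1$ and adds one in degree $\mu+1$. A bad orbit removes and adds one dimension in the same degree. For large $N$, different ratios involve disjoint ranges of degrees. Hence, by Lemma \ref{lem:bounded},
\[
b_d^\lambda(t_2)-b_d^\lambda(t_1)=m^\lambda_{d-1}-m^\lambda_{d+1}.
\]
Summing these identities, we get
\begin{equation}\label{eq:sum}
m_d^\lambda=\sum_{j\geq0}\Big(b^\lambda_{d-1-2j}(t_1)-b^\lambda_{d-1-2j}(t_2)\Big).
\end{equation}

\smallskip
\emph{Step 2: positivity.} Suppose that $0\in\Lambda$. The good orbits of ratio zero have bounded index, and the number of them with action in $(t_1,t_2]$ tends to infinity with $N$. This contradicts the bound $m^0_d\leq D$ given by \eqref{eq:sum}. Suppose next that $\Lambda$ contains some $\lambda<0$. A good orbit of this ratio with action close to $t_2$ has index $d<\lambda t_1-C_1$. For such $d$ the right-hand side of \eqref{eq:sum} is non-positive, which is again a contradiction. So all mean indices are positive.

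\smallskip
\emph{Step 3: an Euler characteristic identity.} Let $M^\lambda_d$ be the total number of good orbits with ratio $\lambda$ and index $d$. There is a constant $C_2$, independent of $N$, such that for $\lambda t_1+C_2\leq d\leq\lambda t_2-C_2$ we have $m^\lambda_d=M_d^\lambda$, and \eqref{eq:sum} becomes
\[
M_d^\lambda=\sum_{d'\not\equiv d\ (\mathrm{mod}\ 2)}b_{d'}^\lambda(t_1).
\]
For each $\lambda$ choose an even integer $d_\lambda$ such that $d_\lambda+n-1$ and $d_\lambda+n$ lie in this range. By \eqref{eq:euler},
\begin{equation}\label{eq:one}
\sum_{\lambda\in\Lambda}\Big(M^\lambda_{d_\lambda+n-1}-M^\lambda_{d_\lambda+n}\Big)=(-1)^n\chi(V^{t_1})=1 .
\end{equation}

\smallskip
\emph{Step 4: recurrence.} Fix a small $\eps>0$, and write $\|\cdot\|$ for the distance to $\Z$. We claim that for large $N$ one can choose $d=d_\lambda$ so that every prime orbit $x$ of ratio $\lambda$ has an even multiplicity $k=k(x)$ with
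\[
|k\hmu(x)-d|<\eps\quad\text{and}\quad\|k\theta_l\|<\eps\ \text{ for all }l.
\]
Indeed, consider the integers $i$ for which all the numbers $i/\hmu(x)$ and $2i\theta_l/\hmu(x)$ are very close to integers. They form a set with bounded gaps. Take $d=2i$, and let $k$ be twice the integer nearest to $i/\hmu(x)$.

Fix $J$ with $J\hmu(x)>2n+1$ for all $x$, and assume that $\eps$ is small in terms of $J$. Then \eqref{eq:index} gives the following.
\begin{itemize}
\item If $|j|>J$, then $|\mu(x^{k+j})-d|>n$ and $|\mu(x^j)|>n$.
\item If $0<|j|\leq J$, then $\mu(x^{k+j})=d+\mu(x^j)$, and $x^{k+j}$ is good if and only if $x^j$ is. Moreover, $\mu(x^j)<n-1$ for $j<0$.
\item We have $\mu(x^k)\leq d+n-1$. Equality holds exactly when $x$ is elliptic and $\{k\theta_l\}<\eps$ for all $l$.
\end{itemize}
Let $Z$ be the number of prime orbits, of all ratios, for which equality holds in the last item. Then \eqref{eq:one} turns into
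\[
M_{n-1}+Z-M_n=1 .
\]
Under condition (b) we get $Z\geq1$ for every small $\eps$. As there are finitely many prime orbits, one of them is definite. \qed

\subsection{Definite orbits}\label{sec:definite}
Let $x$ be a definite orbit of period $A$, and let $p$ be the number of prime orbits. Fix $i\in\N$ such that
\[
s:=A/2^i<c/(p+1).
\]
The set of $k\in\N$ satisfying
\begin{equation}\label{eq:small}
2^i\{k\theta_l\}<\min\{\theta_l,1-\theta_l\}\quad\text{for all }l
\end{equation}
is non-empty, and so it has bounded gaps. Choose such a $k$ for which $T:=kA$ satisfies $[T-c,T+c]\subset I_N$ for some $N$.

\smallskip
\emph{Step 1: a non-zero product.} All iterates of $x$ are good. We have $T\in I_N$ and $A-2^iT=-2^i(T-s)\in-I_{N+i}$. By Proposition \ref{prop:stable}, there are classes
\[
\gamma\in V^T,\quad\rho(\gamma)=\hat x^k,\qquad\text{and}\qquad\xi\in V^{A-2^iT},\quad\rho(\xi)=\hat x^{1-2^ik}.
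\]
By \eqref{eq:small}, $\{(1+jk)\theta_l\}=\theta_l+j\{k\theta_l\}\in(0,1)$ whenever $|j|\leq2^i$. Hence $\delta(k,1+jk)=m$ for $-2^i\leq j<2^i$. Repeated use of Lemma \ref{lem:local}(i) gives
\[
\rho\big(\gamma^{2^{i+1}}\xi\big)=\hat x^{1+2^ik}\neq0 .
\]

\smallskip
\emph{Step 2: halving.} For $0\leq j\leq i$, let
\[
\phi_j\colon V^{2^j(s-T)}\to V^{2^j(s+T)}
\]
be multiplication by $\gamma^{2^{j+1}}$. All these spaces have dimension $D$ by \eqref{eq:max}. By Lemma \ref{lem:double}, $\phi_j=0$ implies $\phi_{j+1}=0$. Step 1 shows that $\phi_i\neq0$, and therefore $\phi_0\neq0$.

The map $\phi_0$ is the composition of two multiplications by $\gamma$,
\[
V^{s-T}\longrightarrow V^s\longrightarrow V^{s+T},
\]
and the middle space is spanned by $e_s$. So there is $\gamma'\in V^{s-T}$ with
\[
\gamma\gamma'=e_s .
\]

\smallskip
\emph{Step 3: $D=1$.} The interval $(T,T+c)$ contains at most $p$ points of $\CS$. Hence it contains a segment $[t,t+s]$ disjoint from $\CS$. Multiplication by $e_s$ is an isomorphism $V^t\to V^{t+s}$ of $D$-dimensional spaces. By Step 2 it factors through $V^{t+s-T}$, which is one-dimensional because $0<t+s-T<c$. Thus $D=1$.

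\smallskip
\emph{Step 4: dynamical convexity.} Since $D=1$, we can take $I=(0,c)$, and then Proposition \ref{prop:stable} applies to every $\tau>0$. The one-dimensional space $V^t$ starts in degree $n$, and its degree never decreases. A good orbit $y$ removes a class of degree $\mu(y)-1$, so $\mu(y)\geq n+1$. In particular, this holds for all prime orbits. By \eqref{eq:defect}, every prime orbit $y$ satisfies
\[
\mu(y^{j+1})\geq\mu(y^j)+\mu(y)-m>\mu(y^j),\qquad j\geq1 .
\]
Hence the flow is dynamically convex, and the proof of Theorem \ref{thm:criterion} is complete. \qed

\section{Proof of Theorem \ref{thm:ineq}}

Now $n=3$ and $m=2$. All mean indices are positive by Theorem \ref{thm:criterion}. By \eqref{eq:index}, every closed orbit has $\mu\geq0$: indeed $\mu>-e$, and $\mu$ is even when $e=2$. Let $N_d$ be the number of all closed orbits of index $d$, and let $B_d=N_d-M_d$ be the number of bad ones.

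\subsection{Cycles produced by products}

\begin{Lemma}\label{lem:squares}
Let $z$ be a closed orbit with $\mu(z)\geq2$ and $\mu(z^2)\leq3$. Then $L(z^2)$ has a generator of degree three, and this generator lifts.
\end{Lemma}

\begin{proof}
Write $z=x^k$. By \eqref{eq:defect}, $\delta(k,k)=2\mu(z)-\mu(z^2)\leq2$. Hence $\mu(z)=2$, and there are two cases.
\begin{itemize}
\item[(i)] $\mu(z^2)=2$ and $\delta(k,k)=2$. Then $x$ is elliptic and all its iterates are good. The generator of degree three is $\hat x^{2k}$.
\item[(ii)] $\mu(z^2)=3$ and $\delta(k,k)=1$. The indices of $z$ and $z^2$ have different parities, so $k$ is odd and $z^2$ is bad. The generator of degree three is $\check x^{2k}$.
\end{itemize}
The even integers $j$ for which all $\|j\theta_l\|$ are small form a set with bounded gaps. Choose such a $j$ with $(j\pm k)\CA(x)\in I_N$ for some $N$, and set
\[
a=k+j,\qquad b=k-j .
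\]
In both cases $x^a$ and $x^b$ are good, and their actions lie in $I_N$ and $-I_N$. By Proposition \ref{prop:stable}, the generators $\hat x^a$ and $\hat x^b$ lift. The numbers $\{a\theta_l\}$ and $\{b\theta_l\}$ are close to $\{k\theta_l\}$, so $\delta(a,b)=\delta(k,k)$ by \eqref{eq:defect}. By Lemma \ref{lem:local}, the product of the two lifts is a lift of the required generator.
\end{proof}

\subsection{The rank count}
Take a convex radial Hamiltonian whose slope is more than twice the action of every orbit of index at most three. Separate it, and apply Proposition \ref{prop:model}. The complexes $(C,\p)$ and $(C',\p')$ vanish in negative degrees. In degrees $d\leq2$, each has $N_d+N_{d-1}$ generators. In degree three, each has $N_3+N_2+1$, the extra generator being the origin.

\smallskip
\emph{Step 1: counting cycles.} The homology of either complex in degrees $d\leq2$ does not change when the slope increases, so it vanishes by (F1). Computing the ranks successively, we find that in both complexes the spaces of cycles in degrees $0,1,2,3$ have dimensions
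\begin{equation}\label{eq:cycles}
N_0,\quad N_1,\quad N_2,\quad N_3+1 .
\end{equation}
Consider the space
\[
\CZ=\big\{v_1+v_3\in C_1\oplus C_3\ \big|\ \p v_1=0,\ \p v_3=\Delta_1v_1\big\}.
\]
It contains all $\p$-cycles of degree three. It also contains the part in degrees $\leq3$ of every odd $\p_T$-cycle. By \eqref{eq:cycles}, $\dim\CZ\leq N_1+N_3+1$.

The basis of $C_1\oplus C_3$ consists of the origin and one generator for each orbit of index at most three. So it has $N_0+N_1+N_2+N_3+1$ elements, all of distinct action. Exactly $\dim\CZ$ of them are leading terms of elements of $\CZ$. Call the others \emph{exceptional}. Then
\begin{equation}\label{eq:lower}
\#\{\text{exceptional generators}\}\geq N_0+N_2 .
\end{equation}

\smallskip
\emph{Step 2: locating the exceptional generators.} The origin is a cycle, so it is not exceptional. Let $y$ be an orbit of index at most three, and consider its generator of odd degree.
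\begin{itemize}
\item Suppose that $y$ has odd multiplicity and even index. The generator is $\hat y$, and it is not exceptional by (T1).
\item Suppose that $y=z^2$ with $\mu(z)\geq2$. The generator is not exceptional by Lemma \ref{lem:squares}.
\item Suppose that $y=z^2$ with $\mu(z)\leq1$. By (T2), the generator is not exceptional if the degree-one generator of $z$ is the leading term of a $\p'$-cycle. By \eqref{eq:cycles}, this condition fails for exactly $N_0$ of the $N_0+N_1$ orbits $z$ of index at most one.
\end{itemize}
The remaining orbits are those of odd multiplicity and of index one or three. Let $O$ be their number. We have shown that at most $N_0+O$ generators are exceptional. Together with \eqref{eq:lower}, this gives
\begin{equation}\label{eq:N2}
M_2+B_2=N_2\leq O .
\end{equation}

\smallskip
\emph{Step 3: squares of the orbits of index one.} Let $z$ be a good orbit of index one. It is not elliptic, since its index is odd. Hence $e\leq1$, and $\mu(z^2)\in\{1,2,3\}$ by \eqref{eq:defect}. Thus $z^2$ is either a good orbit of index one or three, or a bad orbit of index two.

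There are $M_1+M_3+B_2$ orbits of these two kinds. Among them are the $M_1$ squares just considered, which have even multiplicity, and the $O$ orbits of odd multiplicity from Step 2. Therefore
\[
O\leq M_3+B_2 .
\]
Combining this with \eqref{eq:N2}, we conclude that $M_2\leq M_3$. \qed

\begin{Remark}\label{rmk:dim}
Step 3 uses the fact that, for $n=3$, the square of an orbit of index $n-2$ has index at most $n$. This is false for $n\geq4$, where such an orbit can have two elliptic blocks and its square can have index $2n-2$. The count above then no longer closes.
\end{Remark}

\end{document}
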